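\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Special subvarieties and parallel transport]
{Special subvarieties in Mumford-Tate varieties via parallel transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y^0$ be a smooth, horizontal algebraic subvariety of a Mumford-Tate variety
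$X=\Gamma\backslash D$. Mohajer, M\"uller-Stach and Zuo proved that $Y^0$ is special if it contains a
connected union of special curves which has big monodromy and satisfies relative proportionality,
and if a dimension condition holds at one point. We give a short proof of this theorem, including the
case $X=A_g$. By the Gauss equation, relative proportionality makes the tangent bundle of $Y^0$ parallel
along the curves. A linear differential equation then shows that the Hodge tensors annihilated by the
tangent space are constant along them. The proof uses neither Simpson's correspondence, nor
polystability, nor the structure theory of variations of Hodge structure over Shimura curves.
\end{abstract}

\maketitle

\section{Introduction}

Mumford-Tate domains are the homogeneous spaces in which period maps take their values \cite{cmp,ggk}.
Let $V$ be a $\Q$-vector space with a bilinear form $Q$, and let $G\subset{\rm Aut}(V,Q)$ be a connected
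reductive $\Q$-group with Lie algebra $\fg$. Let $D$ be a $G(\R)^+$-conjugacy class of homomorphisms
$h_x\colon S^1\to G(\R)$ which define Hodge structures of a fixed weight on $V$, polarized by $Q$.
Here $h_x(z)$ acts on $V_x^{p,q}$ by $z^{p-q}$. A Mumford-Tate variety is a quotient
\[
\pi\colon D\longrightarrow X=\Gamma\backslash D
\]
by a discrete subgroup $\Gamma\subset G(\Q)$. The action is taken to be free, so that $V$ descends to a
local system on $X$. The spaces $\fg_x^{-1,1}$ form the horizontal tangent bundle $T^h$, and a
subvariety is horizontal if it is tangent to $T^h$. Subvarieties are closed and irreducible.

The (special) Mumford-Tate group $M_x$ of $x\in D$ is the smallest $\Q$-subgroup of $G$ whose real points
contain $h_x(S^1)$. A horizontal algebraic subvariety of $X$ is \emph{special of Shimura type} if it is
the image of an orbit $M_x(\R)^+x$. In the moduli space $A_g$ of principally polarized abelian varieties
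these are the usual special subvarieties \cite{moonen}. The Andr\'e-Oort conjecture, proved for $A_g$ by
Tsimerman \cite{tsimerman}, recognizes them by a Zariski dense set of CM points.

One may instead try to recognize them by finitely many special subvarieties of positive dimension.
For orthogonal Shimura varieties this was done by M\"uller-Stach, Viehweg and Zuo \cite{mvz09} with
divisors, and by M\"uller-Stach and Zuo \cite{mz11} with curves. Mohajer, M\"uller-Stach and Zuo
\cite{mmz} obtained a criterion for $A_g$ and for all Mumford-Tate varieties. The purpose of this note is
to give a simpler proof of their criterion.

We fix the following data throughout. Let $Y^0\subset X$ be a smooth, horizontal, quasi-projective
subvariety with unipotent monodromies at infinity, and let $Y$ be a smooth compactification with normal
crossing boundary $S_Y$. Let $\varphi_i\colon C_i^0\to Y^0$ be finitely many special curves
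(see Section~\ref{curves}) such that
\[
\Sigma=\bigcup_i\varphi_i(C_i^0)
\]
is connected. Choose a base point in $\Sigma$ and a point $y\in D$ above it. Let $\tY$ be the connected
component of $\pi^{-1}(Y^0)$ through $y$, and let $\Gamma_\Sigma\subset\Gamma_Y\subset\Gamma$ be the
images of $\pi_1(\Sigma)$ and $\pi_1(Y^0)$. Thus $Y^0=\Gamma_Y\backslash\tY$.

For $x\in\tY$ we write $T_x\subset\fg_x^{-1,1}$ for the holomorphic tangent space of $\tY$. The Higgs
field on $V^\otimes=\bigoplus_kV^{\otimes k}$ in a direction $\xi\in T_x$ is the Lie algebra action of
$\xi$. Duals of $V$ are not needed, since $Q$ identifies them with $V$. A tensor $t\in V^\otimes$ is
\emph{Hodge at $x$} if it is fixed by $h_x(S^1)$.

\begin{definition}[\cite{mmz}]
The space of \emph{infinitesimally parallel Hodge tensors} at $x\in\tY$ is
\[
W_x=\{t\in V^\otimes\mid t\text{ is Hodge at }x,\text{ and }\xi t=0\text{ for all }\xi\in T_x\}.
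\]
Let $H=H_y\subset G$ be the $\Q$-subgroup which fixes $W_y$ pointwise, let $\fh$ be its Lie algebra, and
put $D_H=H(\R)^+y$.
\end{definition}

The first two hypotheses of the criterion are:
\begin{itemize}
\item[(BIG)] The groups $\Gamma_\Sigma$ and $\Gamma_Y$ have the same $\Q$-Zariski closure in $G$.
\item[(LIE)] One has $\dim D_H\le\dim Y$.
\end{itemize}
The third one prescribes, for each compactified special curve $\varphi\colon C\to Y$ with set of cusps
$S_C$, the degree of the logarithmic normal bundle
\[
N_{C/Y}=\varphi^*T_Y(-\log S_Y)/T_C(-\log S_C).
\]

\subsection{The criterion for $X=A_g$}

Let $A_g$ carry a level structure of level at least $3$. Suppose that $Y$ lies in a smooth toroidal
compactification $\overline A_g$ and meets its normal crossing boundary transversely. Put
$d=\deg T_C(-\log S_C)<0$. The logarithmic normal bundle of $C$ in $\overline A_g$ is an orthogonal sum
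$R_0\oplus R_1\oplus R_2$ of bundles of slopes $d$, $d/2$ and $0$, some of which may vanish
(Example~\ref{siegel}). Put $N^0_{C/Y}=N_{C/Y}\cap R_0$ and $N^1_{C/Y}=N_{C/Y}\cap(R_0\oplus R_1)$.

\begin{theorem}[{\cite[Thm.~1.5]{mmz}}]\label{mainAg}
Assume {\rm(BIG)} and {\rm(LIE)}, and assume that each $C=C_i$ satisfies
\begin{equation}\label{rpcAg}
\deg N_{C/Y}=\frac{\rk N^0_{C/Y}+\rk N^1_{C/Y}}{2}\cdot\deg T_C(-\log S_C).
\end{equation}
Then $Y^0$ is special in $A_g$.
\end{theorem}

\subsection{The criterion for a Mumford-Tate variety $X=\Gamma\backslash D$}

In general, let $E$ be the Deligne extension of $\varphi^*T^h$ to $C$, and put
$N_{C/X}=E/T_C(-\log S_C)$. This bundle contains $N_{C/Y}$ as a subsheaf. In Sections~\ref{curves}
and~\ref{relprop} we show that the curvature of the Hodge metric splits it into eigenbundles,
\[
N_{C/X}=R_0\oplus\dots\oplus R_s,\qquad \mu(R_0)<\dots<\mu(R_s),
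\]
where $\mu=\deg/\rk$. This is the decomposition used in \cite{mmz}, see Remark~\ref{compare}. Put
\[
N^j_{C/Y}=N_{C/Y}\cap(R_0\oplus\dots\oplus R_j),\qquad r_j=\rk\bigl(N^j_{C/Y}/N^{j-1}_{C/Y}\bigr).
\]

\begin{definition}[Relative proportionality]\label{defrpc}
The curve $C$ satisfies (RPC) if
\[
\deg N_{C/Y}=\sum_{j=0}^s r_j\,\mu(R_j).
\]
\end{definition}

In \cite{mmz} the condition is written as the system of equalities
$\mu(N^j_{C/Y}/N^{j-1}_{C/Y})=\mu(R_j)$. Multiplying these by $r_j$ and adding gives the equality above,
which is all we use.

\begin{theorem}[{\cite[Thm.~1.9]{mmz}}]\label{main}
Assume {\rm(BIG)} and {\rm(LIE)}, and assume that each $C_i$ satisfies {\rm(RPC)}. Then $Y^0$ is special
of Shimura type. More precisely, $\tY=D_H$, the group $H$ is the Mumford-Tate group of a very general
point of $\tY$, and at $y$ one has
\[
\fh_\C=\fh^{-1,1}\oplus\fh^{0,0}\oplus\fh^{1,-1},\qquad \fh^{-1,1}=T_y.
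\]
In particular, $D_H$ is Hermitian symmetric.
\end{theorem}

Theorem~\ref{mainAg} is the case $G={\rm Sp}(2g)$ of Theorem~\ref{main}, by Example~\ref{siegel}.

\subsection*{Strategy of the proof}

We pass through the following condition.
\begin{itemize}
\item[(Hdg)] Every tensor in $W_y$ is Hodge at every point of $\tY$.
\end{itemize}

\begin{proposition}\label{HdgLie}
Conditions {\rm(Hdg)} and {\rm(LIE)} imply the conclusions of Theorem~\ref{main}.
\end{proposition}

\begin{proof}
We use the standard facts on generic Mumford-Tate groups proved in Lemma~\ref{generic}. By (Hdg) and
part (i) of that lemma, $W_y$ consists exactly of the tensors which are Hodge on all of $\tY$. By parts
(ii) and (iii), $H=M_x$ for very general $x\in\tY$, and $\tY\subset D_H$. Both $\tY$ and $D_H$ are closed,
connected submanifolds of $D$, so (LIE) gives $\tY=D_H=M_x(\R)^+x$. Comparing tangent spaces at $y$, we get
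$\bigoplus_{p>0}\fh^{-p,p}=T_y\subset\fg_y^{-1,1}$.
\end{proof}

It therefore remains to prove:

\begin{theorem}\label{key}
If {\rm(BIG)} holds and each $C_i$ satisfies {\rm(RPC)}, then {\rm(Hdg)} holds.
\end{theorem}

The plan of carrying $W_y$ around $\Sigma$ and then applying (BIG) is due to M\"uller-Stach and Zuo
\cite[Sect.~3]{mz11}, and is also followed in \cite{mmz}. What changes here is the reason why $W_y$ can be
carried along a curve. In those papers the local system on $C^0$ is decomposed following Viehweg and Zuo
\cite{vz}, and $N_{C/Y}$ is split by polystability and induction on the filtration. The thickened Higgs
field on every tensor power is then decomposed according to slopes. Finally, Simpson's correspondence
\cite{simpson} turns the slope zero parts of its kernels into unitary local systems, which have to be
compared with the real structure.

We replace these steps by two observations about the single bundle $T^h$. First, (RPC) is the case of
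equality in one curvature inequality, and it forces $T_{Y^0}$ to be parallel along $C^0$
(Proposition~\ref{gauss}). Second, $W_x$ is constant on any path along which $T_{Y^0}$ is parallel
(Lemma~\ref{constant}). The second statement is local and has nothing to do with special curves.

The first observation is a new proof of the orthogonal splitting in \cite[Prop.~1.5(i)]{mz11}. That
relative proportionality makes $Y^0$ resemble a Shimura variety infinitesimally along $C^0$ was already
pointed out in \cite{mvz09}. Numerical equalities are also used to prove total geodesy in
\cite{mvz12,cgt}. Our tools are classical: the canonical connection of a homogeneous space and
\'E.~Cartan's symmetry argument \cite[Chap.~X, XI]{kn}, the use of the Gauss equation as in the
Kobayashi-L\"ubke theorem \cite[Chap.~V]{kobayashi}, and a boundary estimate for Chern forms of the
kind found in \cite{zucker}. The only deep results we quote are Schmid's, stated in
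Theorem~\ref{schmid}.

\section{Hodge classes and parallel transport}\label{hodge}

A holomorphic section of a Hermitian bundle on a punctured disc with coordinate $z$ will be called
\emph{moderate} if its norm is $O(|z|^{-\varepsilon})$ as $z\to0$, for every $\varepsilon>0$.

\begin{theorem}[Schmid]\label{schmid}
Consider a polarized variation of Hodge structure on a smooth, connected quasi-projective variety $B^0$,
with unipotent monodromies along the boundary of a normal crossing compactification $B$.
\begin{itemize}
\item[(i)] The Hodge filtration extends to a filtration of the Deligne extension by subbundles. The
extended Hodge bundles are compatible with duals and pullbacks, and the Higgs field has logarithmic poles.
If $B$ is a curve, a holomorphic section of a Hodge bundle extends across a puncture if and only if it is
moderate for the Hodge metric.
\item[(ii)] {\rm(Theorem of the fixed part.)} A global flat section which has type $(p,p)$ at one point
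has type $(p,p)$ at every point.
\end{itemize}
\end{theorem}

See \cite[(4.12), (6.6), (7.22)]{schmid}, where the monodromy is assumed to preserve a lattice. Without
this assumption, (i) is \cite[Thm.~A]{deng} together with the statement following it. Part (ii) reduces
to curves, where Schmid needs the lattice only to bound the norm of an invariant flat section near a
puncture. That bound is proved in general in \cite{ss}.

The bundle $T^h=F^{-1}\fg/F^0\fg$ carries the $G(\R)^+$-invariant Hodge metric. Let $\nabla$ be its Chern
connection. As for any Hodge bundle, $\nabla v$ is obtained by differentiating $v$ as a $\fg_\C$-valued
function and projecting the result to $\fg_x^{-1,1}$. From now on, \emph{parallel} refers to $\nabla$.

Let $c\colon[0,1]\to\tY$ be a smooth path with velocity $\xi(\tau)\in T_{c(\tau)}$. The element
$\xi+\bar\xi$ lies in $\fg_\R$, so the linear differential equation
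\begin{equation}\label{ode}
a'=(\xi+\bar\xi)\,a,\qquad a(0)=1,
\end{equation}
defines a path $a\colon[0,1]\to G(\R)^+$.

\begin{lemma}\label{transport}
One has $c(\tau)=a(\tau)c(0)$, and $\Ad a(\tau)$ is the parallel transport of $T^h$ along $c$.
\end{lemma}

\begin{proof}
The tangent space of $D$ at $c(\tau)$ is $\fg_\C/F^0\fg$, and $\bar\xi\in F^0\fg$. Hence the velocity of
$c$ is the infinitesimal action of $\xi+\bar\xi$, and $a(\tau)^{-1}c(\tau)$ has derivative zero. For
$v\in\fg^{-1,1}_{c(0)}$, the vector $v(\tau)=\Ad a(\tau)v$ therefore lies in $\fg^{-1,1}_{c(\tau)}$. Its
derivative $[\xi+\bar\xi,v(\tau)]$ lies in $\fg^{-2,2}_{c(\tau)}\oplus\fg^{0,0}_{c(\tau)}$, so $v(\tau)$
is parallel.
\end{proof}

\begin{lemma}\label{constant}
If the subspaces $T_{c(\tau)}\subset T^h$ are parallel along $c$, then $W_{c(0)}=W_{c(1)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{transport}, the hypothesis says that $T_{c(\tau)}=\Ad a(\tau)\,T_{c(0)}$. Hence
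\eqref{ode} can be written as
\[
a'=a\,(\eta+\bar\eta),\qquad \eta=(\Ad a)^{-1}\xi\in T_{c(0)}.
\]
A tensor $t\in W_{c(0)}$ is annihilated by $\eta$, and also by $\bar\eta$ because $t$ is real. So
$(at)'=0$, and $t=a(1)t$. Thus $t$ is Hodge at $a(1)c(0)=c(1)$, and is annihilated by
$\Ad a(1)\,T_{c(0)}=T_{c(1)}$. This proves $W_{c(0)}\subset W_{c(1)}$. Reversing the path gives the other
inclusion.
\end{proof}

The next lemma is well known, see \cite[Chap.~III]{ggk}.

\begin{lemma}\label{generic}
Let $W_{\rm gen}\subset V^\otimes$ be the space of tensors which are Hodge at every point of $\tY$, and
let $M\subset G$ be its pointwise stabilizer. Then
\begin{itemize}
\item[(i)] $W_{\rm gen}\subset W_x$ for every $x\in\tY$;
\item[(ii)] $M=M_x$ for very general $x\in\tY$;
\item[(iii)] $\tY\subset M(\R)^+y$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A homogeneous element of $W_{\rm gen}$, of type $(p,p)$, is a flat section of $F^p$. The Higgs field is
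induced by the flat connection, and so annihilates it.

(ii) The locus where a rational tensor is Hodge is a closed analytic subset of $\tY$. Outside countably
many proper such subsets, the Hodge tensors at $x$ are thus exactly the elements of $W_{\rm gen}$. The
group $M_x$ is the pointwise stabilizer of the Hodge tensors at $x$ \cite[Chap.~I]{ggk}.

(iii) By (i), the coefficient $\xi+\bar\xi$ of \eqref{ode} lies in ${\rm Lie}\,M(\R)$ for every path
starting at $y$. Hence $a(1)\in M(\R)^+$, and $c(1)=a(1)y$.
\end{proof}

\section{Special curves in $X=\Gamma\backslash D$}\label{curves}

A \emph{special curve} is an unramified map $\varphi\colon C^0\to X$ from a Shimura curve, induced by a
morphism from its Shimura datum to $(G,D)$. Thus $\varphi$ lifts to an immersion $f\colon\H\to D$ of the
upper half plane, and there is a homomorphism $\rho\colon G'\to G$ of $\Q$-groups with
$h_{f(u)}=\rho\circ h'_u$. Here $h'_u\colon S^1\to G'(\R)^+$ is the homomorphism attached to $u\in\H$.
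In particular, $f$ is equivariant for the transitive action of $G'(\R)^+$ on $\H$.

Suppose that $\varphi(C^0)\subset Y^0$. As in \cite{mmz}, we compactify $\varphi$ to a finite map
$C\to Y$ from a smooth projective curve, with $\varphi^{-1}(S_Y)=S_C$. Let $\omega$ be the hyperbolic area
form of $C^0$, scaled to have total area $1$. We write the curvature $\Theta$ of $\varphi^*T^h$ as
\[
\tfrac{\sqrt{-1}}{2\pi}\,\Theta=A\,\omega,
\]
with a self-adjoint endomorphism $A$ of $\varphi^*T^h$.

\begin{lemma}\label{cartan}
There is an orthogonal decomposition
\[
\varphi^*T^h=T_{C^0}\oplus R_0\oplus\dots\oplus R_s
\]
into parallel subbundles, such that $A$ acts on $R_j$ by a constant $\lambda_j$, with
$\lambda_0<\dots<\lambda_s$. It extends to a decomposition of $E$ whose first summand is $T_C(-\log S_C)$.
\end{lemma}

\begin{proof}
Let $P$ be either $A$ or the orthogonal projection onto $T_{C^0}$, pulled back to $\H$. Then $P$ is
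invariant under $G'(\R)^+$, and hence so is $\nabla P$. The element $h'_u(\sqrt{-1})$ fixes $u$, and acts
by $-1$ both on $T_u\H$ and on $\fg^{-1,1}_{f(u)}$. It therefore acts by $-1$ on endomorphism-valued
$1$-forms at $u$, so that $\nabla P=0$. It follows that $T_{C^0}$ and its orthogonal complement are
parallel, and in particular stable under $A$. Let the $R_j$ be the eigenbundles of the parallel
endomorphism $A$ on this complement.

The projections onto the summands are parallel, hence holomorphic, and they do not increase norms. By
Theorem~\ref{schmid}(i) they extend to $E$. On $T_{C^0}$ the Hodge metric is invariant, hence a multiple of
the hyperbolic metric. At a cusp, the norm of $z\,\partial/\partial z$ is thus comparable to
$|\log|z||^{-1}$, so this vector field generates the moderate sections of $T_{C^0}$.
\end{proof}

We keep the notation $R_j$ for the extended summands, so that $N_{C/X}=\bigoplus_jR_j$. By
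Theorem~\ref{schmid}(i), the Higgs field of $Y^0$ gives a map $\varphi^*T_Y(-\log S_Y)\to E$, which over
$C^0$ is the inclusion of a subbundle. Hence $N_{C/Y}$ is a subsheaf of $\bigoplus_jR_j$, and over $C^0$
it is a subbundle with
\begin{equation}\label{split}
\varphi^*T_{Y^0}=T_{C^0}\oplus N_{C/Y}.
\end{equation}

\section{Relative proportionality in $X=\Gamma\backslash D$}\label{relprop}

We first check that the cusps cannot increase a degree.

\begin{lemma}\label{degree}
Let $L$ be a line bundle on $C$ with a smooth Hermitian metric over $C^0$, for which local generators at
the cusps are moderate. Suppose that its Chern form satisfies $c_1(L)\le\lambda\omega$ for a constant
$\lambda$. Then $\deg L\le\lambda$, and equality implies $c_1(L)=\lambda\omega$.
\end{lemma}

\begin{proof}
At each cusp $p$ choose a coordinate $z$ and a generator $\sigma$ of $L$. Let $m_p(\tau)$ be the mean of
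$\log\|\sigma\|$ over the circle $|z|=e^{-\tau}$. If $C'$ is the complement of the discs
$|z|<e^{-\tau_p}$, then Stokes' theorem gives
\[
\deg L=\int_{C'}c_1(L)+\sum_{p\in S_C}m_p'(\tau_p).
\]
Since $m_p(\tau)\le\varepsilon\tau+O(1)$ for every $\varepsilon>0$, we have
$\liminf_{\tau\to\infty}m'_p(\tau)\le0$. Letting each $\tau_p$ tend to infinity along a suitable sequence,
we obtain by monotone convergence
\[
\deg L\le\lambda-\int_{C^0}\bigl(\lambda\omega-c_1(L)\bigr).\qedhere
\]
\end{proof}

By Theorem~\ref{schmid}(i), the lemma applies to $\det R_j$ and to its dual. This gives
$\mu(R_j)=\lambda_j$.

\begin{proposition}\label{gauss}
One has $\deg N_{C/Y}\le\sum_jr_j\,\mu(R_j)$. If $C$ satisfies {\rm(RPC)}, then $\varphi^*T_{Y^0}$ is a
parallel subbundle of $\varphi^*T^h$.
\end{proposition}

\begin{proof}
Put $N=N_{C/Y}$ and $\lambda=\sum_jr_j\lambda_j$. The subsheaves $N^j_{C/Y}$ are saturated in $N$, so they
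form a flag of subbundles. At a point of $C^0$, choose an orthonormal basis $(e_k)$ of $N$ adapted to this
flag. The $r_j$ vectors added at step $j$ lie in $R_0\oplus\dots\oplus R_j$, where $A\le\lambda_j$. Hence
$\sum_k\langle Ae_k,e_k\rangle\le\lambda$.

Let $\beta$ be the second fundamental form of $N$ in $\varphi^*T^h$. With its norm suitably normalized,
the trace of the Gauss equation \cite[Chap.~I, \S6]{kobayashi} reads
\[
c_1(\det N)=\Bigl(\sum_k\langle Ae_k,e_k\rangle-\|\beta\|^2\Bigr)\omega
\le\bigl(\lambda-\|\beta\|^2\bigr)\omega.
\]
At a cusp, $\det N$ is generated by a wedge product of sections of $E$, which is moderate. By
Lemma~\ref{degree} we get $\deg N\le\lambda$, and equality forces $\beta=0$. In that case $N$ is parallel,
and so is $\varphi^*T_{Y^0}$, by \eqref{split} and Lemma~\ref{cartan}.
\end{proof}

The rest of this section only matches our notation with that of \cite{mmz}.

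\begin{remark}\label{compare}
In \cite[Sect.~6]{mmz} and \cite[Sect.~1]{mz11}, the bundle $N_{C/X}$ is placed in an orthogonal sum of
Hermitian bundles $\mathcal L^m\otimes\mathcal U$, where $\mathcal L^2=\Omega^1_C(\log S_C)$ has the
hyperbolic metric and $\mathcal U$ is unitary flat. Its summands are obtained by collecting the terms of
equal slope. On such a term the curvature endomorphism is multiplication by the slope, so these summands
are our $R_j$. The filtration called Harder-Narasimhan in those papers is the one by increasing slopes
used here.
\end{remark}

\begin{example}\label{siegel}
For $X=A_g$ one has $T^h=S^2V^{0,1}$, and $E$ is the pullback of the logarithmic tangent bundle of
$\overline A_g$ \cite[Chap.~IV]{fc}. Let $\xi$ be a unit tangent vector of $C^0$. By Griffiths' curvature
formula, $A$ is a multiple of the action of $[\xi,\bar\xi]$. The elements $\xi,\bar\xi$ generate a copy of
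$\mathfrak{sl}_2$, in which $\xi$ has weight $2$. Since $\xi^2=0$ on $V_\C$, the weights on
$V^{0,1}\subset\ker\xi$ are among $1,0$, and those on $T^h$ are among $2,1,0$. By Lemma~\ref{degree}, $A$
acts on $T_{C^0}$ by $d=\deg T_C(-\log S_C)$. The possible slopes are therefore $d$, $d/2$ and $0$. So (RPC)
reads $\deg N_{C/Y}=(r_0+r_1/2)\,d$, which is \eqref{rpcAg}.
\end{example}

\section{Proof of Theorem~\ref{key}}

\begin{proof}[Proof of Theorem~\ref{key}]
By Proposition~\ref{gauss} and Lemma~\ref{constant}, the map $x\mapsto W_x$ is constant on $f(\H)$, for
every lift $f\colon\H\to\tY$ of one of the curves $\varphi_i$. The map $\coprod_iC_i^0\to\Sigma$ is finite
and surjective. Hence each point of $\tY\cap\pi^{-1}(\Sigma)$ has a neighbourhood in this set which is
covered by lifts through that point, and $x\mapsto W_x$ is locally constant on $\tY\cap\pi^{-1}(\Sigma)$.
For $\gamma\in\Gamma_\Sigma$, a loop in $\Sigma$ lifts to a path in this set from $y$ to $\gamma y$.
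Therefore
\[
\gamma W_y=W_{\gamma y}=W_y.
\]

The space $W_y$ is the direct sum of its homogeneous parts. Fix one of them, $W=W_y\cap V^{\otimes k}$. The
stabilizer of the subspace $W$ is a $\Q$-algebraic group containing $\Gamma_\Sigma$. By (BIG) it contains
$\Gamma_Y$.

Since $W$ consists of Hodge tensors at $y$, the polarization $Q^{\otimes k}$ is positive definite on
$W_\R$. Choose an orthonormal basis $(w_l)$ and put
\[
w=\sum_l w_l\otimes w_l.
\]
The group $\Gamma_Y$ acts on $W_\R$ by isometries, so it fixes $w$. Thus $w$ is a global flat section over
$Y^0$ which is fixed by $h_y(S^1)$. By Theorem~\ref{schmid}(ii), it is fixed by $h_x(S^1)$ for every
$x\in\tY$. As $W_\R$ is the smallest subspace whose tensor square contains $w$, it is stable under
$h_x(S^1)$. The dimension of the space of invariants of $h_x(S^1)$ in $W_\R$ is the mean value of the
character. It is therefore continuous in $x$, hence constant, and it equals $\dim W$ at $x=y$. So every
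tensor in $W$ is Hodge at every point of $\tY$, which is (Hdg).
\end{proof}

Together with Proposition~\ref{HdgLie}, this proves Theorems~\ref{main} and~\ref{mainAg}.

\begin{remark}
The intermediate condition in \cite{mmz} is (Mon), the inclusion $\Gamma_Y\subset H$. We did not need it,
but it can be read off from the proof. If $\Gamma$ preserves a lattice, then $\Gamma_Y$ preserves a lattice
and a definite form in each $W$, and so acts on $W$ through a finite group. Since $H$ is defined by
finitely many tensors, (Mon) holds after a finite \'etale cover of $Y^0$. If $\Gamma$ is also neat, as for
$A_g$ with level at least $3$, then no cover is needed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{cmp} J. Carlson, S. M\"uller-Stach, C. Peters, \emph{Period mappings and period domains},
2nd ed., Cambridge Univ. Press, 2017.

\bibitem{cgt} M. Costantini, D. Greb, C. Tamborini, \emph{Arakelov inequalities and characterization of
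totally geodesic ball quotients in $\mathcal A_g$}, arXiv:2609.37023.

\bibitem{deng} Y. Deng, \emph{On the nilpotent orbit theorem of complex variations of Hodge structure},
Forum Math. Sigma 11 (2023), e106.

\bibitem{fc} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{ggk} M. Green, P. Griffiths, M. Kerr, \emph{Mumford-Tate groups and domains},
Ann. of Math. Stud. 183, Princeton Univ. Press, 2012.

\bibitem{kobayashi} S. Kobayashi, \emph{Differential geometry of complex vector bundles},
Princeton Univ. Press, 1987.

\bibitem{kn} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry}, Vol.~II,
Interscience, 1969.

\bibitem{mmz} A. Mohajer, S. M\"uller-Stach, K. Zuo, \emph{Special subvarieties in Mumford-Tate
varieties}, Doc. Math. 24 (2019), 523--544; arXiv:1410.4654.

\bibitem{mvz12} M. M\"oller, E. Viehweg, K. Zuo, \emph{Stability of Hodge bundles and a numerical
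characterization of Shimura varieties}, J. Differential Geom. 92 (2012), 71--151.

\bibitem{moonen} B. Moonen, \emph{Linearity properties of Shimura varieties. I},
J. Algebraic Geom. 7 (1998), 539--567.

\bibitem{mvz09} S. M\"uller-Stach, E. Viehweg, K. Zuo, \emph{Relative proportionality for subvarieties of
moduli spaces of K3 and abelian surfaces}, Pure Appl. Math. Q. 5 (2009); arXiv:0801.2834.

\bibitem{mz11} S. M\"uller-Stach, K. Zuo, \emph{A characterization of special subvarieties in orthogonal
Shimura varieties}, Pure Appl. Math. Q. 7 (2011); arXiv:1008.5301.

\bibitem{ss} C. Sabbah, C. Schnell, \emph{Degenerating complex variations of Hodge structure in dimension
one}, arXiv:2206.08166.

\bibitem{schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping},
Invent. Math. 22 (1973), 211--319.

\bibitem{simpson} C. Simpson, \emph{Harmonic bundles on noncompact curves},
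J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{tsimerman} J. Tsimerman, \emph{The Andr\'e-Oort conjecture for $\mathcal A_g$},
Ann. of Math. 187 (2018), 379--390.

\bibitem{vz} E. Viehweg, K. Zuo, \emph{A characterization of certain Shimura curves in the moduli stack of
abelian varieties}, J. Differential Geom. 66 (2004), 233--287.

\bibitem{zucker} S. Zucker, \emph{Remarks on a theorem of Fujita},
J. Math. Soc. Japan 34 (1982), 47--54.

\end{thebibliography}

\end{document}
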